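\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newcommand{\M}{\mathbb{M}}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\op}{{\rm op}}
\newcommand{\cop}{{\rm cop}}
\newcommand{\id}{{\rm id}}
\newcommand{\Ra}{\Rightarrow}
\newcommand{\oA}{{\overline A}}
\newcommand{\oB}{{\overline B}}

\swapnumbers
\newtheorem{thm}{}[section]

\title{Antipodes and generators of noetherian Hopf algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be a Hopf algebra. The Hopf modules and Hopf contramodules of $H$ are
described by the Fundamental Theorem, but the same description holds for
$H^\op$ only if the antipode is bijective. Skryabin conjectured in 2006 that
every noetherian Hopf algebra over a field has a bijective antipode.

We prove this conjecture. It suffices that $H$ is noetherian on one side, and
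the base may be any commutative ring. Over a field the antipode is also
bijective if $H$ has finite uniform dimension or satisfies a polynomial
identity. The proof rests on the fact that a subcoalgebra which has a common
denominator in a sub-bialgebra lies in the Hopf subalgebra generated by that
sub-bialgebra. The same fact shows that Hopf envelopes of noetherian bialgebras
are noetherian, and that a noetherian Hopf algebra without free subalgebras of
rank two is finitely generated. The last result answers a question of Wu and
Zhang for Hopf algebras with a polynomial identity and for those of finite
Gelfand--Kirillov dimension.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The aim of this paper is to prove that the antipode of a noetherian Hopf algebra
is bijective, and to apply the method of proof to Hopf envelopes and to the
finite generation of noetherian Hopf algebras.

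A bialgebra $H$ over a commutative ring $R$ is a Hopf algebra exactly when the
functor $-\ot_RH$ is an equivalence from $R$-modules to right Hopf modules.
B\"ohm, Brzezi\'nski and Wisbauer \cite[8.11]{BBW} showed that the same is true
for the adjoint functor $\Hom_R(H,-)$ and Hopf contramodules. Both
characterisations depend on a choice of sides. If left actions are combined with
right coactions, one is dealing with the bialgebra $H^\op$, and this is a Hopf
algebra only if the antipode $S$ of $H$ is bijective. For this reason
bijectivity of $S$ is a standing hypothesis in much of Hopf--Galois theory and
of the homological theory of Hopf algebras. It cannot be omitted in general.
Takeuchi \cite{Tak} constructed Hopf algebras whose antipode is not bijective,
and injectivity and surjectivity can each fail while the other holds (see
Schauenburg \cite{Sch}).

Finite dimensional Hopf algebras have bijective antipodes by Larson and Sweedler
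\cite{LS}. Skryabin \cite{Sk1} proved that the antipode of a noetherian Hopf
algebra over a field is injective, and that it is bijective if the algebra is
moreover semiprime, or finitely generated with a polynomial identity. He
conjectured that these extra hypotheses are unnecessary; see also the surveys
\cite{Bro}, \cite{Goo}. Later the conjecture was confirmed under homological
assumptions by L\"u, Oh, Wang and Yu \cite{LOWY}, and for residually finite
dimensional Hopf algebras by Skryabin \cite{Sk2}. Our main result (see
\ref{main}) is:
\begin{quote}
{\em Every left or right noetherian Hopf algebra over a commutative ring has a
bijective antipode.}
\end{quote}
In particular, a Hopf algebra is left noetherian if and only if it is right
noetherian.

Skryabin obtains surjectivity from a perfect or artinian ring of quotients, and
the existence of such a ring is itself a difficult problem. We use much less.
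Suppose that a subcoalgebra $C$ is multiplied into a sub-bialgebra $B$ by a
single non-zero element of $B$, which may well be a zero divisor. The elements
with this property form a one-sided coideal, and this forces $C$ into the Hopf
subalgebra generated by $B$ (see \ref{key}). One such element can be found by
comparing ranks of free modules. Applied to $B=S(H)$, this gives surjectivity of
the antipode.

The same argument bears on a second problem. Wu and Zhang
\cite[Question 5.1]{WZ} asked whether every noetherian Hopf algebra over a field
is finitely generated as an algebra. This is known for commutative Hopf algebras
by Molnar \cite{Mol}, and for pointed ones by Jia and Zhang \cite{JZ}. We prove
it for all noetherian Hopf algebras that contain no free algebra on two
generators (see \ref{affine}). These include all noetherian Hopf algebras which
satisfy a polynomial identity or have finite Gelfand--Kirillov dimension. In the
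presence of free subalgebras we obtain only a criterion, and the question is not
settled here.

We first collect the ring theory that is needed, and then prove the statement on
denominators. It is applied in turn to the antipode, to the Hopf subalgebra
generated by a sub-bialgebra, and to finite generation, all over a field.
Finally we pass to arbitrary commutative base rings and extend the list of
characterisations in \cite[8.11]{BBW} for noetherian bialgebras (see
\ref{char}).

\section{Ring-theoretic framework}

No coproduct occurs in this section. Most of the arguments are classical, and we
give them in the form in which they will be used. Until Section \ref{sec.rings},
$k$ is a field, $\ot$ means $\ot_k$, and algebras are non-zero unital
$k$-algebras. Subalgebras contain the unit. An algebra is {\em affine} if it is
finitely generated as an algebra. The transpose of a matrix $X$ is written $X^t$.

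\begin{thm}\label{defs}{\bf Finiteness conditions.} \em
An algebra $A$ is {\em weakly finite} if $XY=1$ implies $YX=1$ for square
matrices $X,Y$ over $A$. It satisfies the {\em left strong rank condition} if
there is no monomorphism of left $A$-modules $A^{n+1}\to A^n$ for any $n\geq 1$
(see \cite[Section 1]{Lam}). It has {\em subexponential growth} if
$\lim_m(\dim V^m)^{1/m}=1$ for each finite dimensional subspace $V$ containing
$1$. This holds if $A$ has finite Gelfand--Kirillov dimension. It passes to
subalgebras and excludes free subalgebras on two generators.

Let $B$ be a subalgebra of $A$. A {\em left denominator in $B$} of a subset
$F\subset A$ is a {\em non-zero} element $u\in B$ with $uF\subset B$. No
regularity of $u$ is required.
\end{thm}

\begin{thm}\label{examples}{\bf Algebras with these properties.}
Let $A$ be an algebra.
\begin{enumerate}[\rm(1)]
\item If $A$ has finite uniform dimension as a left module, in particular if it
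is left noetherian, then it is weakly finite and satisfies the left strong rank
condition.
\item If $A$ has subexponential growth, then it satisfies the left and the right
strong rank condition.
\item If $A$ satisfies a polynomial identity, then it is weakly finite and has
subexponential growth.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Uniform dimension is additive on direct sums and monotone on submodules. This
excludes embeddings $A^{n+1}\to A^n$, and also isomorphisms $A^n\cong A^n\oplus P$
with $P\neq0$.

(2) A monomorphism $A^{n+1}\to A^n$ is given by a matrix with entries in a finite
dimensional subspace $V\ni1$. It embeds $(V^m)^{n+1}$ in $(V^{m+1})^n$. Hence
$\dim V^{m+1}\geq(1+\frac1n)\dim V^m$ for all $m$, and the growth is exponential.

(3) Affine algebras with a polynomial identity have finite Gelfand--Kirillov
dimension \cite[Chapter 10]{KL}. If $XY=1\neq YX$ in $M_n(A)$, then the elements
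$Y^i(1-YX)X^j$, $i,j\geq0$, form an infinite system of non-zero matrix units.
This is impossible, since $M_n(A)$ satisfies a multilinear identity.
\end{proof}

\begin{thm}\label{matrix}{\bf Denominators of matrices.}
Let $B$ satisfy the left strong rank condition. Let $X\in M_n(B)$ be such that
$YX=0$ implies $Y=0$ for $Y\in M_n(B)$. Then $YX=u1_n$ for some $Y\in M_n(B)$ and
some non-zero $u\in B$.
\end{thm}

\begin{proof}
The map $B\oplus M_n(B)\to M_n(B)$, $(u,Y)\mapsto u1_n-YX$, is a homomorphism of
left $B$-modules $B^{n^2+1}\to B^{n^2}$. So its kernel contains some
$(u,Y)\neq(0,0)$, and $u\neq0$ by the hypothesis on $X$.
\end{proof}

The block matrices in the next proof come from Cohn's construction of rational
closures \cite[Section 7.1]{Coh}.

\begin{thm}\label{rational}{\bf Denominators of rational expressions.}
Let $B$ be a subalgebra of $A$ which satisfies the left strong rank condition.
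Let $\Sigma$ be the set of all entries of the matrices $X^{-1}$, where $X$ is a
square matrix over $B$ that is invertible over $A$. Then the linear span of
$\Sigma$ is a subalgebra containing $B$, and each of its finite subsets has a
left denominator in $B$.
\end{thm}

\begin{proof}
For two such matrices $X,X'$ and a matrix $Z$ over $B$ of suitable size,
$$
\begin{pmatrix}X&-Z\\0&X'\end{pmatrix}^{-1}=
\begin{pmatrix}X^{-1}&X^{-1}ZX'^{-1}\\0&X'^{-1}\end{pmatrix}.
$$
The choice $X=X'=1$ gives $B\subset\Sigma$. Taking a matrix unit for $Z$ shows
that $\Sigma$ is closed under products. The choice $Z=0$ shows that any finitely
many elements of $\Sigma$ are entries of one matrix $X^{-1}$. For this $X$ choose
$u$ and $Y$ as in \ref{matrix}. Then $uX^{-1}=Y$ has its entries in $B$.
\end{proof}

The following is one direction of the description of flat ring epimorphisms in
\cite[Theorem XI.2.1]{Ste}. Recall that a ring map $B\to A$ is an epimorphism if
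and only if $x\ot1=1\ot x$ in $A\ot_BA$ for all $x\in A$.

\begin{thm}\label{flat}{\bf Flat extensions.}
Let $B$ be a subalgebra of $Q$. Suppose that for each finite subset $F\subset Q$
there are finitely many $s_i\in Q$, $b_i\in B$ with $\sum_is_ib_i=1$ and
$b_iF\subset B$. Then $Q$ is a flat right $B$-module, $B\to Q$ is a ring
epimorphism, and $L=Q(L\cap B)$ for every left ideal $L$ of $Q$.
\end{thm}

\begin{proof}
Each $x\in F$ can be written as $x=\sum_is_i(b_ix)$ with $b_ix\in B$. This gives
the claim on left ideals, and also $1\ot x=\sum_is_i\ot b_ix=x\ot1$ in
$Q\ot_BQ$. A relation $\sum_jx_ja_j=0$ with $x_j\in F$ and $a_j\in B$ is a
consequence of the relations $\sum_j(b_ix_j)a_j=0$ in $B$. So $Q$ is flat by the
equational criterion.
\end{proof}

The remaining two items are used only in Section \ref{sec.affine}. In them $A$ is
a left noetherian algebra, $N$ is its largest nilpotent ideal, and $E$ is the
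semisimple artinian left quotient ring of $\oA=A/N$ given by Goldie's theorem.
The image of a subalgebra $B$ in $\oA$ is denoted by $\oB$. We call $B$
{\em large} if for each finite subset $F\subset E$ there is an element
$t\in\oB$, invertible in $E$, with $tF\subset\oB$. The algebra $A$ itself is
large, and so is any subalgebra containing a large one.

\begin{thm}\label{lift}{\bf Lifting denominators.}
There is a finite subset $G\subset A$ with the following property. If $B$ is a
large subalgebra containing $G$, then every finite subset of $A$ has a left
denominator in $B$.
\end{thm}

\begin{proof}
Let $G$ contain generators of each of the finitely many non-zero left ideals
$N^j$, $j\geq1$. Let $T$ be the set of elements of $B$ whose image in $E$ is
invertible. It is closed under products and does not contain $0$. Since $B$ is
large, each finite subset of $A$ is multiplied into $B+N$ by some element of $T$.

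Let $F$ be a finite subset of $B+N^j$, $j\geq1$. Write each $x\in F$ as
$x=b+\sum_la_lg_l$ with $b\in B$, $a_l\in A$ and $g_l\in G\cap N^j$. Choose
$u\in T$ which multiplies all the $a_l$ that occur into $B+N$. Then
$uF\subset B+N^{j+1}$. As $N$ is nilpotent, finitely many such steps give the
required element of $T$.
\end{proof}

The first step of the next proof is the argument of Faith and Utumi \cite{FU}. We
also use Jategaonkar's lemma (see \cite[Section 10]{Lam}): if $d,d'$ are non-zero
elements of a $k$-algebra $P$ without zero divisors and $Pd\cap Pd'=0$, then $d$
and $d'$ freely generate a free $k$-algebra.

\begin{thm}\label{large}{\bf Epimorphisms and large subalgebras.}
Suppose that $A$ contains no free algebra on two generators. Then there is a
finite subset $G'\subset A$ such that a subalgebra $B\supset G'$ is large
whenever $B\to A$ is a ring epimorphism.
\end{thm}

\begin{proof}
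Let $E_1,\dots,E_r$ be the simple components of $E$.

{\em Step 1. Each $E_i$ has a full system of matrix units $e^i_{ab}$, whose
centraliser $D_i$ in $E_i$ is a division algebra, and a non-zero element
$d_i\in D_i$ with $d_ie^i_{ab}\in\oA$ for all $a,b$.}
Fix $i$, and start with any full system $f_{ab}$ whose centraliser is a division
algebra. Choose $u\in\oA$, invertible in $E$, with all $uf_{ab}\in\oA$, and put
$e_{ab}=uf_{ab}u^{-1}$. Choose $y\in\oA$, invertible in $E$, with all
$ye_{ab}\in\oA$. The projection of $\oA$ to $E_i$ is a left order in a simple
artinian ring, so it is prime. Hence $(uf_{11})z(ye_{11})\neq0$ for some
$z\in\oA$. The element $d_i=\sum_ce_{c1}uzy\,e_{1c}$ commutes with the $e_{ab}$,
and $d_ie_{ab}=(uf_{a1})z(ye_{1b})$ is an element of $\oA$ which is non-zero for
$a=b=1$.

Let $G'$ consist of preimages in $A$ of all $d_ie^i_{ab}$. Take $B\supset G'$
such that $B\to A$ is an epimorphism, and put
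$$
B_i=\{d\in D_i\;:\;de^i_{ab}\in\oB\mbox{ for all }a,b\}.
$$
This subspace contains $d_i$. It is closed under products, since
$dd'e^i_{ab}=(de^i_{a1})(d'e^i_{1b})$.

{\em Step 2. The subalgebra $P_i=k+B_i$ of $D_i$ is a left Ore domain.}
Otherwise $P_id\cap P_id'=0$ for some non-zero $d,d'\in P_i$. After multiplying
them by $d_i$ on the left, we may assume $d,d'\in B_i$. They freely generate a
free algebra. Let $x,x'\in B$ be preimages of $de^i_{11}$ and $d'e^i_{11}$. If
$x,x'$ satisfied a non-trivial polynomial relation, then multiplication by $x$
would give one without constant term, and this would hold for $d,d'$ as well. So
$x,x'$ freely generate a free subalgebra of $A$, contrary to the hypothesis.

Let $D'_i\subset D_i$ be the division algebra of left fractions of $P_i$, and let
$E'=\bigoplus_{i,a,b}D'_ie^i_{ab}$. This is a semisimple subalgebra of $E$.

{\em Step 3. We have $E'=E$.} Write $x\in\oB$ as $x=\sum x^i_{ab}e^i_{ab}$ with
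$x^i_{ab}\in D_i$. For all $c,c'$,
$$
d_ix^i_{ab}d_i\,e^i_{cc'}=(d_ie^i_{ca})\,x\,(d_ie^i_{bc'})\in\oB .
$$
Thus $d_ix^i_{ab}d_i\in B_i$, so $x^i_{ab}\in D'_i$. This shows $\oB\subset E'$.
The composite $B\to A\to\oA\to E$ is an epimorphism and factors through $E'$.
Hence $x\ot1=1\ot x$ in $E\ot_{E'}E$ for all $x\in E$. Since $E'$ is semisimple,
there is a left $E'$-linear projection $\pi:E\to E'$. Applying $\id\ot\pi$ gives
$x=\pi(x)\in E'$.

Now let $F\subset E$ be finite. By Step 3, $D_i=D_i'$. So there are non-zero
$t_i\in B_i$ with $t_ix^i_{ab}\in B_i$ for all $x\in F$ and all $a,b$: take a
common left denominator in $P_i$ and multiply it by $d_i$ on the left. The
element $t=\sum_{i,a}t_ie^i_{aa}$ lies in $\oB$, is invertible in $E$, and
satisfies $tF\subset\oB$.
\end{proof}

\section{Denominators in Hopf algebras}

Let $H$ be a Hopf algebra over $k$ with coproduct $\Delta$, counit $\eps$ and
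antipode $S$. We write $\Delta(h)=h_1\ot h_2$, with summation understood. Nothing
is assumed about injectivity or surjectivity of $S$.

\begin{thm}\label{coideal}{\bf Coideals and coefficient matrices.} \em
The antipode reverses products and coproducts, and $\eps\circ S=\eps$. So $S(B)$
is a sub-bialgebra whenever $B$ is one. The bialgebra $H^{\op,\cop}$, with
product and coproduct reversed, is a Hopf algebra with the same antipode. Passing
to it interchanges left and right in all statements.

A {\em right coideal} is a subspace $V$ with $\Delta(V)\subset V\ot H$. Since
$v=\eps(v_1)v_2$, a non-zero right coideal contains an element on which $\eps$
takes the value $1$. Every finite subset of a coalgebra lies in a finite
dimensional subcoalgebra. For subspaces $V,W\subset H$ we have
$(V\ot H)\cap(H\ot W)=V\ot W$.

Let $V$ be a right coideal with finite basis $(e_j)$, and write
$\Delta(e_j)=\sum_ie_i\ot c_{ij}$. We call $c=(c_{ij})$ a {\em coefficient
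matrix} of $V$. Then $\Delta(c_{ij})=\sum_lc_{il}\ot c_{lj}$ and
$\eps(c_{ij})=\delta_{ij}$. Hence, with $S$ applied to each entry,
\begin{equation}\label{inverse}
c\,S(c)=1=S(c)\,c .
\end{equation}
If $V$ is a subcoalgebra, then it is spanned by the entries of $c$. Since $S$
reverses products, any square matrix $Y$ over $H$ of the same size as $c$
satisfies
\begin{equation}\label{transpose}
S(Yc^t)^t=S(c)\,S(Y)^t .
\end{equation}
\end{thm}

All later results depend on the following observation.

\begin{thm}\label{key}{\bf Subcoalgebras with a denominator.}
Let $B$ be a sub-bialgebra and $C$ a subcoalgebra of $H$.
\begin{enumerate}[\rm(1)]
\item If $uC\subset B$ for some non-zero $u\in B$, then $u$ can be chosen such
that $\eps(u)=1$ and
$$
S(u_1)\ot u_2x\in S(B)\ot B\quad\mbox{for all }x\in C .
$$
Moreover, $C+S(C)\subset S(B)B$.
\item If $Cw\subset B$ for some non-zero $w\in B$, then $C+S(C)\subset BS(B)$.
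\end{enumerate}
\end{thm}

\begin{proof}
(1) Put $U=\{u\in B: uC\subset B\}$, and let $u\in U$, $x\in C$. Since
$\Delta(x)\in C\ot C$, we have $ux_1\ot x_2\in B\ot C$ and
$x_1\ot ux_2\in C\ot B$. Therefore
\begin{align}
u_1x\ot u_2&=u_1x_1\ot u_2x_2S(x_3)
 =\Delta(ux_1)\,(1\ot S(x_2))\ \in\ B\ot H,\label{first}\\
S(u_1)\ot u_2x&=x_1S(u_1x_2)\ot u_2x_3
 =(x_1\ot1)\,(S\ot\id)\Delta(ux_2)\ \in\ H\ot B.\label{second}
\end{align}
The left hand side of \eqref{first} also lies in $H\ot B$, so it lies in
$B\ot B$. The left hand side of \eqref{second} also lies in $S(B)\ot H$, so it
lies in $S(B)\ot B$.

Write $\Delta(u)=\sum_ia_i\ot b_i$ with $a_i,b_i\in B$ and the $b_i$ linearly
independent. By \eqref{first}, $a_ix\in B$ for all $x\in C$, that is, $a_i\in U$.
So $U$ is a right coideal. It is non-zero by hypothesis, and hence we can choose
$u\in U$ with $\eps(u)=1$. For this $u$, \eqref{second} and \eqref{first} give
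$$
x=S(u_1)\,(u_2x)\in S(B)B,\qquad S(x)=S(u_1x)\,u_2\in S(B)B .
$$

(2) This is (1) for the Hopf algebra $H^{\op,\cop}$.
\end{proof}

\section{The antipode over a field}

Injectivity and surjectivity of $S$ follow from different finiteness conditions.
The first statement is due to Skryabin \cite[Theorem A]{Sk1}. We include a proof
for completeness.

\begin{thm}\label{inj}{\bf Injectivity.}
The antipode of a weakly finite Hopf algebra is injective.
\end{thm}

\begin{proof}
Let $V$ be a finite dimensional right coideal and $V_0=V\cap\ker S$. It suffices
to show $V_0=0$. For $v\in V_0$ we have $S(v_2)\ot S(v_1)=\Delta(S(v))=0$, and
hence $v_1\ot S(v_2)\in V_0\ot H$. Form the coefficient matrix $c$ of $V$ with
respect to a basis which begins with a basis of $V_0$. In the corresponding block
form,
$$
S(c)=\begin{pmatrix}X&*\\0&*\end{pmatrix},\qquad
c=\begin{pmatrix}Y&*\\Z&*\end{pmatrix}.
$$
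By \eqref{inverse}, $YX=1$ and $ZX=0$. Weak finiteness gives $XY=1$, so $Z=0$.
This means that $V_0$ is a right coideal. Since $\eps=\eps\circ S$ vanishes on
it, $V_0=0$.
\end{proof}

\begin{thm}\label{surj}{\bf Surjectivity.}
For a Hopf algebra $H$ with injective antipode, the following are equivalent:
\begin{enumerate}[\rm(a)]
\item $S$ is bijective;
\item for each coefficient matrix $c$ there are a square matrix $Y$ over $H$ and
a non-zero $u\in H$ with $Yc^t=u1$;
\item for each finite dimensional subcoalgebra $C$ there is a non-zero
$w\in S(H)$ with $Cw\subset S(H)$.
\end{enumerate}
These conditions hold if $H$ satisfies the left or the right strong rank
condition.
\end{thm}

\begin{proof}
(a)$\Ra$(b). Take $Y=S^{-1}(c)^t$. By \eqref{transpose} and \eqref{inverse},
$S(Yc^t)^t=S(c)c=1$, so $Yc^t=1$.

(b)$\Ra$(c). Let $c$ be a coefficient matrix of $C$, and let $Yc^t=u1$ with
$u\neq0$. Put $w=S(u)$, which is non-zero since $S$ is injective. By
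\eqref{transpose}, $S(c)S(Y)^t=w1$. Multiplying by $c$ on the left gives
$S(Y)^t=cw$. The entries of $c$ span $C$, so $Cw\subset S(H)$.

(c)$\Ra$(a). Apply \ref{key}(2) to the sub-bialgebra $B=S(H)$. It gives
$C\subset S(H)S^2(H)=S(H)$ for every finite dimensional subcoalgebra $C$. Hence
$H=S(H)$.

Suppose that $H$ satisfies the left strong rank condition, and let $c$ be a
coefficient matrix. If $Yc^t=0$, then $S(c)S(Y)^t=0$ by \eqref{transpose}. Since
$S(c)$ is invertible, $S(Y)=0$, and so $Y=0$. Thus \ref{matrix} applies to
$X=c^t$ and yields (b). For the right strong rank condition, pass to
$H^{\op,\cop}$.
\end{proof}

Combining \ref{inj}, \ref{surj} and \ref{examples} we arrive at:

\begin{thm}\label{field}{\bf Bijectivity.}
A weakly finite Hopf algebra over a field which satisfies the left or the right
strong rank condition has a bijective antipode. In particular, the antipode of
$H$ is bijective in each of the following cases:
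\begin{enumerate}[\rm(1)]
\item $H$ is left or right noetherian;
\item $H$ has finite uniform dimension as a left or as a right module;
\item $H$ satisfies a polynomial identity;
\item $H$ is weakly finite and has subexponential growth.
\end{enumerate}
\end{thm}

Case (1) is Skryabin's conjecture. We do not know whether weak finiteness can be
omitted in (4).

\section{Hopf algebras generated by bialgebras}

In general, the Hopf subalgebra generated by a sub-bialgebra $B$ is obtained by
adjoining all of $S(B),S^2(B),\dots$. Under the strong rank condition one step is
enough. This is an analogue of Ore's theorem on groups of fractions of
semigroups.

\begin{thm}\label{ore}{\bf Hopf algebras of fractions.}
Let $B$ be a sub-bialgebra of a Hopf algebra $H$, and suppose that $B$ satisfies
the left strong rank condition. Put $Q=S(B)B$.
\begin{enumerate}[\rm(1)]
\item $Q$ is a Hopf subalgebra of $H$.
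\item $Q$ is a flat right $B$-module, and $B\to Q$ is a ring epimorphism.
\item If $B$ is affine, then so is $Q$.
\item If $B$ is left noetherian, then $Q$ is left and right noetherian and has a
bijective antipode.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Let $Q'$ be the subalgebra generated by $B$ and $S(B)$. It is a
sub-bialgebra. By \eqref{inverse}, $S(B)$ is spanned by entries of inverses of
matrices over $B$. So, by \ref{rational}, every finite dimensional subcoalgebra
$C\subset Q'$ has a left denominator in $B$. By \ref{key}(1),
$C+S(C)\subset Q$. Hence $Q'=Q$ and $S(Q)\subset Q$.

(2) Given a finite subset of $Q$, choose a finite dimensional subcoalgebra
$C\subset Q$ containing it, and choose $u$ as in \ref{key}(1). Write
$S(u_1)\ot u_2=\sum_is_i\ot b_i$ with $b_i\in B$ and linearly independent
$s_i\in S(B)$. Then $\sum_is_ib_i=1$ and $b_iC\subset B$, so \ref{flat} applies.

(3) If a subspace $V$ generates $B$, then $V+S(V)$ generates $Q$.

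(4) By the statement on left ideals in \ref{flat}, $Q$ is left noetherian. By
\ref{field}, its antipode is an anti-automorphism, so $Q$ is right noetherian
too.
\end{proof}

Recall that the {\em Hopf envelope} of a bialgebra $B$ is the universal bialgebra
map $B\to H(B)$ into a Hopf algebra (see Manin \cite[Section 7]{Man}).

\begin{thm}\label{envelope}{\bf Hopf envelopes and affine Hopf subalgebras.}
\begin{enumerate}[\rm(1)]
\item The Hopf envelope of a left or right noetherian bialgebra $B$ is noetherian
and has a bijective antipode. It is affine if $B$ is affine.
\item In a Hopf algebra of subexponential growth, every finite subset lies in an
affine Hopf subalgebra.
\end{enumerate}
\end{thm}

\begin{proof}
(1) By symmetry let $B$ be left noetherian. Its image $B'$ in $H(B)$ is a left
noetherian sub-bialgebra, so \ref{ore} applies to it by \ref{examples}(1). The
universal property implies that the Hopf subalgebra $S(B')B'$ is all of $H(B)$.

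(2) Choose a finite dimensional subcoalgebra containing the subset. The
subalgebra it generates is an affine sub-bialgebra, and \ref{ore} applies to it
by \ref{examples}(2).
\end{proof}

\section{Finite generation}\label{sec.affine}

We now use \ref{key} for the question of Wu and Zhang. The denominators are
supplied by \ref{lift} and \ref{large}. The relation between augmentation ideals
and epimorphisms in the next statement is familiar for Hopf subalgebras (compare
\cite{Chi}).

\begin{thm}\label{epi}{\bf Epimorphic sub-bialgebras.}
Let $B$ be a sub-bialgebra of a Hopf algebra $H$ which contains generators of the
left ideal $\ker\eps$ of $H$. Then $B\to H$ is a ring epimorphism.
\end{thm}

\begin{proof}
Consider the linear map $\partial:H\to H\ot_BH$, $h\mapsto h_1\ot S(h_2)$. For
$h\in H$ and $b\in B$,
$$
\partial(hb)=h_1b_1\ot S(b_2)S(h_2)=h_1\ot b_1S(b_2)S(h_2)=\eps(b)\,\partial(h).
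$$
So $\partial$ vanishes on $\ker\eps$, that is, $\partial(h)=\eps(h)\,1\ot1$. For
$x\in H$ it follows that
$x\ot1=x_1\ot S(x_2)x_3=\partial(x_1)\,x_2=1\ot x$.
\end{proof}

\begin{thm}\label{affine}{\bf Affine noetherian Hopf algebras.}
For a noetherian Hopf algebra $H$ over a field, the following are equivalent:
\begin{enumerate}[\rm(a)]
\item $H$ is affine;
\item $H$ has a large affine subalgebra.
\end{enumerate}
These conditions hold if $H$ contains no free algebra on two generators.
\end{thm}

\begin{proof}
(a)$\Ra$(b) is clear, since $H$ itself is large.

(b)$\Ra$(a). Choose a finite dimensional subcoalgebra $C$ which contains
generators of a large subalgebra and the set $G$ of \ref{lift}. The subalgebra
$B$ generated by $C$ is a large sub-bialgebra. By \ref{lift}, each finite
dimensional subcoalgebra of $H$ has a left denominator in $B$. By \ref{key}(1),
$H=S(B)B$, so $H$ is generated by $C+S(C)$.

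Suppose that $H$ contains no free algebra on two generators. Choose a finite
dimensional subcoalgebra which contains the set $G'$ of \ref{large} and a finite
set of generators of the left ideal $\ker\eps$. Let $B$ be the affine
sub-bialgebra it generates. By \ref{epi}, $B\to H$ is an epimorphism. By
\ref{large}, $B$ is large, and so (b) holds.
\end{proof}

Wu and Zhang \cite{WZ} proved that every {\em affine} noetherian Hopf algebra
over a field which satisfies a polynomial identity has finite injective
dimension. The hypothesis of finite generation can now be removed.

\begin{thm}\label{pi}{\bf Polynomial identities and growth.}
Let $H$ be a noetherian Hopf algebra over a field.
\begin{enumerate}[\rm(1)]
\item If $H$ has subexponential growth, in particular if it has finite
Gelfand--Kirillov dimension, then $H$ is affine.
\item If $H$ satisfies a polynomial identity, then $H$ is affine and has finite
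injective dimension.
\end{enumerate}
\end{thm}

\begin{proof}
In both cases $H$ contains no free algebra on two generators. Apply \ref{affine}
and, for (2), the theorem just quoted.
\end{proof}

\section{Hopf algebras over commutative rings}\label{sec.rings}

In this section $R$ is any commutative ring, and no flatness over $R$ is assumed.
A bialgebra over $R$ is called left or right noetherian if it is so as a ring.

\begin{thm}\label{main}{\bf Antipodes of noetherian Hopf algebras.}
Let $H$ be a left or right noetherian Hopf algebra over $R$. Then the antipode of
$H$ is bijective, and $H$ is noetherian on both sides.
\end{thm}

\begin{proof}
By passing to $H^{\op,\cop}$ we may assume that $H$ is left noetherian. The
counit maps $H$ onto $R$, so $R$ is noetherian. For each ideal $I$ of $R$, the
quotient $H/IH$ is a left noetherian Hopf algebra over $R/I$. If its antipode is
surjective, then it is bijective: its square is then a surjective ring
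endomorphism of a left noetherian ring, hence injective. In particular, it
suffices to prove that $S$ is surjective.

Assume that it is not. Choose an ideal $I$ which is maximal among those for which
the antipode of $H/IH$ is not surjective, and replace $R$ and $H$ by $R/I$ and
$H/IH$. Then $H\neq S(H)$, while for every non-zero $r\in R$ the antipode of
$H/rH$ is bijective. In particular,
\begin{equation}\label{modr}
H=S(H)+rH\quad\mbox{for all non-zero }r\in R.
\end{equation}
If $rr'=0$ with $r,r'$ non-zero, then $H=S(H)+r(S(H)+r'H)=S(H)$. So $R$ is an
integral domain. Let $k$ be its field of fractions and let $T$ be the $R$-torsion
submodule of $H$.

The Hopf algebra $H\ot_Rk$ is a central localisation of $H$, so it is left
noetherian. By \ref{field}, its antipode is surjective. Thus for each $h\in H$
there are $a\in H$ and a non-zero $r\in R$ with $rh=S(a)$. Since the antipode of
$H/rH$ is injective, $a=ra'$ for some $a'\in H$. Then $r(h-S(a'))=0$. This shows
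$H=S(H)+T$.

Now $T$ is a left ideal of $H$, hence finitely generated, and so $r_0T=0$ for
some non-zero $r_0\in R$. By \eqref{modr},
$$
H=S(H)+r_0H=S(H)+r_0(S(H)+T)=S(H),
$$
a contradiction. So $S$ is bijective. Being an anti-automorphism, it interchanges
left and right ideals, which gives the last claim.
\end{proof}

We conclude with the consequences for Hopf modules and contramodules. Let $B$ be
a bialgebra over $R$, and let $\M_R$ be the category of $R$-modules. Denote by
$\M^B_B$ the category of right Hopf modules. Denote by ${}_B\M^B$ the category of
left $B$-modules with a right $B$-coaction $\varrho$ satisfying
$\varrho(bm)=\Delta(b)\varrho(m)$; these are the right Hopf modules of $B^\op$. A
{\em right Hopf contramodule} is a right $B$-module with a compatible module
structure over the monad $\Hom_R(B,-)$, as defined in \cite[8.5]{BBW}.

\begin{thm}\label{char}{\bf Characterisations of noetherian Hopf algebras.}
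For a left or right noetherian bialgebra $B$ over $R$, the following are
equivalent:
\begin{enumerate}[\rm(a)]
\item $B$ is a Hopf algebra;
\item $B$ is a Hopf algebra with bijective antipode;
\item $B^\op$ is a Hopf algebra;
\item the map $B\ot_RB\to B\ot_RB$, $a\ot b\mapsto a_1\ot a_2b$, is bijective;
\item the map $B\ot_RB\to B\ot_RB$, $a\ot b\mapsto a_1\ot ba_2$, is bijective;
\item $-\ot_RB:\M_R\to\M^B_B$ is an equivalence;
\item $-\ot_RB:\M_R\to{}_B\M^B$ is an equivalence;
\item $\Hom_R(B,-)$ is an equivalence from $\M_R$ to the right Hopf contramodules
of $B$;
\item $\Hom_R(B,-)$ is an equivalence from $\M_R$ to the right Hopf contramodules
of $B^\op$.
\end{enumerate}
\end{thm}

\begin{proof}
For any bialgebra, (a), (d), (f) and (h) are equivalent by \cite[8.11]{BBW}. The
same result for $B^\op$ gives the equivalence of (c), (e), (g) and (i).

(a)$\Ra$(b) is \ref{main}.

(b)$\Ra$(c). The inverse of a bijective antipode of $B$ is an antipode of
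$B^\op$.

(c)$\Ra$(a) is the implication (a)$\Ra$(c) for $B^\op$, which is again noetherian
on one side.
\end{proof}

\end{document}
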